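\documentclass[reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\e}{{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Periodic Schr\"odinger maps above and below scaling]{Schr\"odinger map flow on periodic domains: instability above scaling and almost sure well-posedness below scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the local theory of the Schr\"odinger map flow on $\T^d$ with the scaling index $d/2$. For maps $\T^2\to\mathbb S^2$ and $\sigma<9/8$, weak Lipschitz dependence fails in every $H^\sigma$ neighborhood of a constant map, even if an arbitrary loss of derivatives is allowed. Hence local well-posedness in the sense of Tu and Zhou does not extend down to scaling. For Gaussian random data, on the other hand, the flow into any compact K\"ahler manifold is almost surely locally well-posed when $\sigma>d/4+1/2$, in all dimensions $d\ge2$. This is the whole subcritical range if $d=2$ and includes supercritical data if $d\ge3$. The first result rests on the modulational instability of a spin wave trapped in a magnetic well. The second combines Gaussian concentration for the nonlinear flow with a velocity averaging lemma for its correlations.
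\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and main results}

Let $d\ge2$, let $\T^d=(\R/2\pi\mathbb Z)^d$, and let $(\N,J)$ be a compact K\"ahler manifold, embedded isometrically in $\R^N$. A Schr\"odinger map is a solution $u\colon[0,T]\times\T^d\to\N$ of
\begin{equation}\label{SMF}
\partial_tu=J(u)\tau(u),\qquad \tau(u)=D_j\partial_ju .
\end{equation}
Here $D$ is the pull-back connection and repeated indices are summed. For $\N=\mathbb S^2$ this is the Landau--Lifshitz equation
\begin{equation}\label{LL}
\partial_tu=u\times\Delta u .
\end{equation}
Smooth solutions conserve $\|\nabla u\|_{L^2}$, and the Sobolev index singled out by scaling is $d/2$.

Tu and Zhou \cite{TZ} recently began the low-regularity study of \eqref{SMF} on $\T^d$. Their notion of local well-posedness in $H^\sigma$ consists of existence, uniqueness and the weak Lipschitz bound
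\begin{equation}\label{WLD}
\|u(t)-v(t)\|_{H^{\sigma-1}}\lesssim\|u(0)-v(0)\|_{H^{\sigma-1}},\qquad t\in[0,T],
\end{equation}
on bounded subsets of $H^\sigma$. They obtain it for $\sigma>d/2+1/2$ when $\N=\mathbb S^2$ and $d\ge3$, and for $\sigma>d/2+5/6$ in general. It is natural to expect $d/2$ to be the true threshold. Small data on $\R^d$ can be treated at that index \cite{BIKT}, and the cubic NLS on $\T^2$ is well-posed in its whole subcritical range \cite{Bo1}.

Our first result shows that this expectation is false in the energy-critical dimension.

\begin{theorem}\label{thm1}
Let $\sigma<9/8$, $Q\in\mathbb S^2$ and $T,\delta,K>0$. There are smooth solutions $u_n,v_n\colon[0,T]\times\T^2\to\mathbb S^2$ of \eqref{LL} such that
\[
\sup_{0\le t\le T}\big(\|u_n(t)-Q\|_{H^\sigma}+\|v_n(t)-Q\|_{H^\sigma}\big)\le\delta,
\qquad
\frac{\|u_n(T)-v_n(T)\|_{H^{-K}}}{\|u_n(0)-v_n(0)\|_{H^{K}}}\longrightarrow\infty .
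\]
In particular \eqref{WLD} fails on $\T^2$ for $1\le\sigma<9/8$, even for small data.
\end{theorem}

Our second result shows that typical data behave much better, and for $d\ge3$ better than scaling predicts. Let $(e_k)_{k\in\mathbb Z^d}$ be the real orthonormal Fourier basis of $L^2(\T^d)$, and let $\gamma_k$ be independent standard Gaussian vectors in $\R^{N_0}$. Given a smooth map $\Phi\colon\T^d\times\R^{N_0}\to\N$, set
\begin{equation}\label{data}
\phi(x)=\Phi(x,g(x)),\qquad g=\sum_kc_k\gamma_ke_k,\qquad 0\le c_k\le\langle k\rangle^{-\sigma-d/2}.
\end{equation}
For dyadic $\lambda$, let $g_\lambda$ be the sum over $|k|\le\lambda$, let $\phi_\lambda=\Phi(x,g_\lambda)$, and let $u_\lambda$ be the smooth solution with data $\phi_\lambda$.

For example, if $\Phi$ is the inverse stereographic projection and $c_k=\langle k\rangle^{-\sigma-d/2}$, then almost surely $\phi\in H^r(\T^d;\mathbb S^2)$ exactly for $r<\sigma$. For a general target one may take $\Phi(x,v)=\exp_{\phi_0(x)}v^\top$, where $\phi_0$ is any smooth map and $v^\top$ is the part of $v\in\R^N$ tangent at $\phi_0(x)$. Thus large data in every homotopy class are allowed.

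\begin{theorem}\label{thm2}
Let $d\ge2$ and $\sigma>d/4+1/2$. Almost surely there is $T>0$ such that all the $u_\lambda$ exist on $[0,T]$ and converge in
\[
C([0,T];H^r)\cap L^2(0,T;C^1)\qquad\text{for every }r<\sigma .
\]
The limit is the only solution of \eqref{SMF} with data $\phi$ and $\nabla u\in L^2(0,T;L^\infty)$. Within this class, solutions depend on their data in the Lipschitz sense \eqref{diff}.
\end{theorem}

For $d=2$ the condition is $\sigma>1$, so it includes the range $1<\sigma<9/8$ of Theorem \ref{thm1}. For $d=3$ it is $\sigma>5/4$, to be compared with the scaling index $3/2$ and with $\sigma>2$ in \cite{TZ}. The gain over scaling is $(d-2)/4$ derivatives.

We do not claim that either exponent is optimal. Theorem \ref{thm1} does not exclude a flow map that is merely continuous, and we do not determine the deterministic threshold for $d\ge3$.

\subsection{Prior works on well-posedness}

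Smooth local solutions were constructed by Ding--Wang \cite{DW} and McGahagan \cite{M}. Differences of solutions were estimated geometrically in \cite{M} and by Song--Wang \cite{SW}, and Lemma \ref{lemdiff} is a variant of their argument. On $\R^d$, small data were treated by Bejenaru \cite{Be} for $\sigma>d/2$, by Bejenaru--Ionescu--Kenig--Tataru \cite{BIKT} for $\sigma=d/2$, and by Li \cite{Li} for K\"ahler targets. On the circle, Jerrard--Smets \cite{JS} proved stability estimates, and ill-posedness in low-regularity norms.

Burq--G\'erard--Tzvetkov \cite{BGT1} discovered that concentration on a closed geodesic makes NLS on the round sphere unstable above scaling. Quasimodes of perturbed flat Laplacians can also concentrate on closed geodesics; see Maci\`a--Rivi\`ere \cite{MR}. In Theorem \ref{thm1} the trapping is produced by the solution itself, and the growth is of Benjamin--Feir type \cite{BF}.

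Random data below scaling go back to Bourgain \cite{Bo2} and Burq--Tzvetkov \cite{BT}. The idea of conditioning on the low frequencies and adapting the linear flow to them is due to Bringmann \cite{Br} and Deng--Nahmod--Yue \cite{DNY}. A geometric equation with random data, the wave maps equation in $1+1$ dimensions, is treated in \cite{BLS}. We know of no earlier supercritical result for \eqref{SMF}.

\subsection{Outline of the proof for Theorem \ref{thm1}}

We fix a small rotating solution $u_*$. Its connection acts on waves of frequency $(-n,0)$ as a potential $nq(x_2)$, whose ground state has width $n^{-1/4}$. We construct an exact travelling wave in this well. Its gradient has size $(\log n)^2$, while its $H^\sigma$ norm is only $n^{\sigma-9/8}$ up to logarithms. Along the well it behaves like a plane wave of the focusing cubic NLS. Its sidebands grow like $\exp(c(\log n)^2t)$, which exceeds every power of $n$.

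\subsection{Outline of the proof for Theorem \ref{thm2}}

The task is to bound $\nabla u_\lambda$ in $L^2_tL^\infty_x$. Where such a bound holds, the flow is Lipschitz in $L^2$. Freeze the Gaussians up to a frequency $\mu$ slightly below $\kappa$. Then $P_\kappa u(t,x)$ is a Lipschitz function of the remaining ones, with constant about $\kappa^{-\sigma}$. By concentration of measure its fluctuation is about $\kappa^{-\sigma}$ \emph{in $L^\infty$}, with no Sobolev loss.

The conditional mean has no randomness left and must be estimated in $L^2$. It solves a linear equation forced by the two- and three-point correlations of the fluctuation, which have size $\kappa^{1-2\sigma}$. Velocity averaging gains another factor $\kappa^{-1/2}$. A Strichartz estimate with a loss of $(d-1)/2$ derivatives then bounds the mean by $\kappa^{d/2-2\sigma}$ in $L^2_tL^\infty_x$. This is better than $\kappa^{-1}$ precisely when $\sigma>d/4+1/2$.

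All these estimates survive conditioning on an arbitrary event, so they can be used in a continuity argument.

\section{Notations and Preliminaries}

\subsection{Littlewood--Paley theory and classical solutions}

Fix a smooth radial $\chi$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For real $r\ge1$, let $P_{\le r}$ be the multiplier $\chi(\xi/r)$ and let $P_{>r}=1-P_{\le r}$. Put $P_1=P_{\le1}$ and $P_r=P_{\le r}-P_{\le r/2}$ for $r\ge2$. We write $L^pL^q$ for $L^p(0,T;L^q)$, $\partial$ for a spatial derivative, and $\Pi$ for the nearest-point projection onto $\N$.

Extending $J$ by zero on normal vectors, we can write \eqref{SMF} as
\begin{equation}\label{weak}
\partial_tu=J(u)\Delta u=\partial_j\big(J(u)\partial_ju\big)-\partial_j\big(J(u)\big)\partial_ju .
\end{equation}
The last expression defines solutions with $\nabla u\in L^2L^\infty$. By \cite{DW}, smooth data have a smooth local solution, which continues as long as its $H^k$ norm stays bounded for a fixed $k>d/2+2$.

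\subsection{Energy estimates}

\begin{lemma}\label{lemdiff}
Suppose $u$ solves \eqref{SMF}, $v$ solves $\partial_tv=J(v)\tau(v)+f$, and $\|\nabla u\|_{L^2L^\infty}+\|\nabla v\|_{L^2L^\infty}\le M$. Then
\begin{equation}\label{diff}
\|u-v\|_{L^\infty L^2}\le C\e^{CM^2}\big(\|u(0)-v(0)\|_{L^2}+\|f\|_{L^1L^2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho$ be a smooth function on $\N\times\N$ that equals $\frac12{\rm dist}^2$ near the diagonal and is positive elsewhere. Then $\rho(p,q)\sim|p-q|^2$. For $W=(u,v)$,
\[
\frac{d}{dt}\int\rho(W)=-\int\nabla^2\rho(\partial_jW,J\partial_jW)+\int\langle\nabla_q\rho,f\rangle .
\]
For nonsmooth maps this follows by mollifying in $x$, since $\partial_tW\in L^2H^{-1}+L^1L^2$.

Near the diagonal, the second variation formula gives
\[
\nabla^2\rho(X,Y)=\langle X_1-\mathcal PX_2,Y_1-\mathcal PY_2\rangle+O(\rho|X||Y|),
\]
where $\mathcal P$ is parallel transport. Since $\mathcal P$ commutes with $J$, the first term vanishes when $Y=JX$. Hence $|\nabla^2\rho(X,JX)|\lesssim\rho|X|^2$ everywhere, and Gronwall's inequality applies.
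\end{proof}

\begin{lemma}\label{lemhigh}
Let $0<\eps<1$ and let $u$ be a smooth solution with $T+\|u(0)\|_{C^1}+\|u\|_{L^2C^{1+\eps}}\le M$. Then, for integers $k\ge2$,
\[
\|u\|_{L^\infty C^{\eps/2}}\lesssim_M1,\qquad\|u\|_{L^\infty H^k}\lesssim_{M,k}1+\|u(0)\|_{H^k}.
\]
\end{lemma}

\begin{proof}
Let $m=1+\|u(t)\|_{C^{1+\eps}}$. We have $|P_\kappa u|\lesssim\min(1,\kappa^{-1-\eps}m)$, and \eqref{weak} gives $|\partial_tP_\kappa u|\lesssim\kappa m+\kappa^{-\eps}m^2$. Therefore $\partial_t|P_\kappa u|^2\lesssim\kappa^{-\eps}m^2$, which proves the first bound.

For the second we use the Gagliardo--Nirenberg inequalities
\begin{equation}\label{GN}
\|\partial^au\|_{L^p}\lesssim\|\nabla u\|_{L^\infty}^{a-2k/p}\|u\|_{H^k}^{2/p},
\qquad 1\le a\le k,\quad\frac{a-1}{2(k-1)}\le\frac1p\le\frac a{2k}.
\end{equation}
Let $V=D^{k-1}\partial u$. Commuting covariant derivatives shows that $D_tV-JD_jD_jV$ is a sum of terms $G(u)\partial^{a_1}u\cdots\partial^{a_l}u$ with $G$ smooth, $l\ge3$, $a_i\ge1$ and $\sum a_i=k+2$. The exponents in \eqref{GN} can then be chosen with $\sum1/p_i=1/2$. Thus
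\[
\frac d{dt}\|V\|_{L^2}\lesssim\|\nabla u\|_{L^\infty}^2\|u\|_{H^k}.
\]
The difference $\partial^ku-V$ is a sum of similar terms with $l\ge2$ and $\sum a_i=k$. For these we use
\[
\|\partial^au\|_{L^{2k/a}}\lesssim\|P_{>r}u\|_{L^\infty}^{1-a/k}\|u\|_{H^k}^{a/k}+r^a .
\]
Taking $r$ large and using the first bound, we get $1+\|V\|_{L^2}\sim_{M,k}1+\|u\|_{H^k}$. Gronwall's inequality concludes the proof.
\end{proof}

\subsection{Strichartz and averaging estimates}

The first estimate below is essentially that of \cite{BGT2}. The second is a quantum version of velocity averaging \cite{GLPS}.

\begin{lemma}\label{lemav}
Let $T\le1$ and $\kappa\ge1$. Then
\begin{equation}\label{Str}
\|P_\kappa v\|_{L^2L^\infty}\lesssim\kappa^{\frac{d-1}2}\log(2\kappa)\big(\|P_\kappa v\|_{L^\infty L^2}+\kappa^{-1}\|(i\partial_t+\Delta)P_\kappa v\|_{L^1L^2}\big).
\end{equation}
Next let $l\in\{2,3\}$, and let $K(t,x_1,\dots,x_l)$ have frequency $O(\kappa)$ in each $x_j\in\T^d$. Put $\mathcal S=i\partial_t\pm\Delta_{x_1}\pm\dots\pm\Delta_{x_l}$, with any signs, and ${\rm tr}\,K=K(t,x,\dots,x)$. For dyadic $\rho$,
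\begin{equation}\label{av}
\|P_\rho\,{\rm tr}\,K\|_{L^2L^2}\lesssim\rho^{-\frac12}\kappa^{\frac{(l-1)d}2}\big(\|K\|_{L^\infty L^2}+\kappa^{-1}\|\mathcal SK\|_{L^1L^2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Following \cite{Ta}, divide $[0,T]$ into $O(\kappa)$ intervals of length at most $1/\kappa$, each carrying at most a fraction $1/\kappa$ of the $L^1L^2$ norm of the forcing. By Duhamel's formula it suffices to prove both bounds for free solutions on one such interval, with an extra factor $\kappa^{-1/2}$.

By Poisson summation, the kernel of $\e^{it\Delta}P_{\le2\kappa}^2$ is $O(\min(\kappa^d,|t|^{-d/2}))$ for $|t|\le1/\kappa$. Its $L^1L^\infty$ norm is therefore $O(\kappa^{d-2}\log(2\kappa))$, and the $TT^*$ argument gives \eqref{Str}.

For \eqref{av}, fix an output frequency $k$ with $\langle k\rangle\sim\rho\lesssim\kappa$, and put $q(\xi)=\sum\pm|\xi_j|^2$. Schur's test gives
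\[
\int_{|t|\le1/\kappa}\Big|\sum_{\xi_1+\dots+\xi_l=k}\widehat K(\xi)\e^{-itq(\xi)}\Big|^2dt\lesssim\frac{n_k}\kappa\sum_{\xi_1+\dots+\xi_l=k}|\widehat K(\xi)|^2,
\]
where $n_k$ is the largest number of these $\xi$ for which $q(\xi)$ lies in an interval of length $\kappa$. We need $n_k\lesssim\kappa^{(l-1)d}/\rho$.

If $l=2$ and the signs differ, then $q=\pm(2k\cdot\xi_1-|k|^2)$. Once the other coordinates of $\xi_1$ are fixed, the one corresponding to the largest entry of $k$ takes $O(\kappa/\rho)$ values.

Otherwise two signs agree, say the first two. Fix $\xi_3$ if $l=3$, and fix all but two coordinates of $\xi_1-\xi_2$. The remaining two lie in an annulus of area $O(\kappa)$ and radius $O(\kappa)$, which contains $O(\kappa)$ lattice points. Hence $n_k\lesssim\kappa^{(l-1)d-1}$.
\end{proof}

\subsection{Gaussian concentration on an arbitrary event}

Let $\A\subset\R^n$ have standard Gaussian measure $q>0$, and put $\ell=2+\log(1/q)$. Write $\E_\A$ for the average over $\A$, $\wt X=X-\E_\A X$, and $\|\cdot\|_r$ for the Gaussian $L^r(\R^n)$ norm. H\"older's inequality gives
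\begin{equation}\label{transfer}
(\E_\A|Y|^p)^{1/p}\le q^{-1/(p\ell)}\|Y\|_{p\ell}\le\e\|Y\|_{p\ell},\qquad p\ge1.
\end{equation}
Tensors carry the Hilbert--Schmidt norm. The use of a Poincar\'e inequality to bound third moment tensors is familiar from convex geometry \cite{El}.

\begin{lemma}\label{lemG}
Let $X_1,X_2,F$ be maps from $\A$ to finite-dimensional Hilbert spaces, with $X_1,X_2$ being $L$-Lipschitz. For unit vectors $v$ and $1\le p<\infty$,
\begin{gather}
(\E_\A|\langle\wt X_1,v\rangle|^p)^{1/p}\lesssim_p\ell L,\label{G1}\\
\|\E_\A[F\otimes\wt X_1]\|\lesssim\ell L\,(\E_\A\|F\|^2)^{1/2},\label{G2}\\
\|\E_\A[\wt F\otimes\wt X_1\otimes\wt X_2]\|\lesssim\ell L^2(\E_\A\|\wt F\|^2)^{1/2}.\label{G3}
\end{gather}
The constants do not depend on $\A$ or on the dimensions.
\end{lemma}

\begin{proof}
We may assume that the spaces are real. By Kirszbraun's theorem, $X_1$ and $X_2$ extend to $L$-Lipschitz maps on $\R^n$. We use the Gaussian inequality \cite{Pi}
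\[
\|Y-\E Y\|_r\le C\sqrt r\,\|\nabla Y\|_r,\qquad r\ge2.
\]
For $Y=\langle X_j,v\rangle$, it gives together with \eqref{transfer} that $|\E_\A Y-\E Y|\lesssim\sqrt\ell L$. Hence $\|\langle\wt X_j,v\rangle\|_r\lesssim\sqrt rL$ for $r\ge\ell$, and \eqref{G1} follows.

Let $B$ be a bilinear form of unit norm and $Y=B(\wt X_1,\wt X_2)$. Then
\[
|\nabla Y|\le L\big(\|B(\cdot,\wt X_2)\|+\|B(\wt X_1,\cdot)\|\big).
\]
By Minkowski's inequality and the preceding bound, $\|\nabla Y\|_{2\ell}\lesssim\sqrt\ell L^2$. Thus \eqref{transfer} gives $(\E_\A|\wt Y|^2)^{1/2}\lesssim\ell L^2$.

For scalar $F$, \eqref{G2} and \eqref{G3} now follow by duality and Cauchy--Schwarz. In general, sum their squares over the coordinates of $F$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

We may assume that $1\le\sigma<9/8$ and that $Q$ is the north pole. Write $y=x_2$. Throughout this section, functions are $2\pi$-periodic in $y$, and all unknowns are invariant under $y\mapsto\pi-y$.

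\subsection{The magnetic well}

In the coordinate $z=(u_1+iu_2)/(1+u_3)$, equation \eqref{LL} reads
\[
i\partial_tz+\Delta z=\Gamma(z)\,\partial_jz\,\partial_jz,\qquad\Gamma(z)=\frac{2\bar z}{1+|z|^2}.
\]
The function $z_*=\e^{i(x_1-\omega t)}\tan(\vartheta(y)/2)$ is a solution if
\begin{equation}\label{ODE}
\vartheta''+(\omega-\cos\vartheta)\sin\vartheta=0 .
\end{equation}
At $\omega=2$, $\vartheta=0$, the linearization of \eqref{ODE} has the one-dimensional kernel spanned by $\sin y$. Lyapunov--Schmidt reduction gives $\vartheta=\alpha\sin y+O(\alpha^3)$ in every $C^k$, with reduced equation
\[
\alpha\big(\omega-2+\tfrac14\alpha^2+O(\alpha^4+\alpha^2|\omega-2|)\big)=0 .
\]
For $\omega$ slightly less than $2$ this has a small simple root $\alpha>0$. Since the root is simple, the linearized operator
\[
L_0=-\partial_y^2-\omega\cos\vartheta+\cos2\vartheta
\]
is invertible, and $L_0^{-1}$ maps $L^1$ to $C^1$. We fix $\alpha$ so small that the corresponding map $u_*$ stays within $\delta/4$ of $Q$ in $H^2$. We also require that $\vartheta$ have exactly one zero in $[-\pi/2,\pi/2]$, and that this zero be simple. Constants may now depend on $\alpha$.

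Define a new unknown $\zeta$ by
\[
z=M(t,x,\zeta)=\e^{i(x_1-\omega t)}\frac{\tan(\vartheta/2)+\zeta}{1-\zeta\tan(\vartheta/2)} .
\]
The functions $K_\beta=\partial_\beta M/\partial_\zeta M$, with $\partial_0=\partial_t$, are
\[
K_1=i\big(\tfrac12(1-\zeta^2)\sin\vartheta+\zeta\cos\vartheta\big),\qquad K_2=\tfrac12\vartheta'(1+\zeta^2),\qquad K_0=-\omega K_1 .
\]
Since $M(t,x,\cdot)$ is a rotation of the sphere, the equation becomes
\[
i(\partial_t\zeta+K_0)+(\partial_j+\partial_\zeta K_j)(\partial_j\zeta+K_j)=\Gamma(\zeta)(\partial_j\zeta+K_j)(\partial_j\zeta+K_j).
\]
Expanding and using \eqref{ODE}, we obtain
\begin{equation}\label{zeta}
i\partial_t\zeta+\Delta\zeta+2i\cos\vartheta\,\partial_1\zeta=\Gamma(\zeta)\partial_j\zeta\partial_j\zeta+a_1\partial_1\zeta+a_2\partial_2\zeta+a_0 .
\end{equation}
Here $a_0,a_1,a_2$ are convergent power series in $\zeta,\bar\zeta$, with coefficients depending only on $y$, and
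\[
a_1=2i(\zeta+\bar\zeta)\sin\vartheta+O(|\zeta|^2),\qquad a_2=O(|\zeta|),\qquad a_0=p_1\zeta+p_2\bar\zeta+O(|\zeta|^2).
\]
The real functions $p_1,p_2$ are given by $p_2=\frac12(\vartheta'^2-\sin^2\vartheta)$ and $-\partial_y^2+p_1+p_2=L_0$.

From now on $n=k(k+1)/2$, with $k$ a large integer. We write $O^*(r)$ for a quantity bounded by $r(\log n)^C$. Set
\[
q=2(1-\cos\vartheta),\qquad\mathcal H=-\partial_y^2+nq .
\]
On our symmetry class, $\mathcal H$ is the Neumann problem on $[-\pi/2,\pi/2]$ with one nondegenerate well. By the harmonic approximation \cite{Si}, its eigenvalues divided by $\sqrt n$ converge to those of a harmonic oscillator. Hence the lowest eigenvalue $E$ and the gap above it are both comparable to $\sqrt n$.

Let $\varphi>0$ be the ground state, normalized by $\|\varphi\|_{L^\infty}=1$. The identity $\int(\varphi'^2+nq\varphi^2)=E\int\varphi^2$ gives $1\lesssim n^{1/8}\|\varphi\|_{L^2}$ and $\|\varphi\|_{L^1}\lesssim n^{-1/8}\|\varphi\|_{L^2}$. Moreover $\|\varphi''\|_{L^1}\le2E\|\varphi\|_{L^1}$, because $\int nq\varphi=E\int\varphi$. With H\"older's inequality it follows that
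\begin{equation}\label{phi}
\int\varphi\sim\int\varphi^2\sim\int\varphi^4\sim n^{-1/4},\qquad\|\varphi'\|_{L^\infty}\lesssim n^{1/4}.
\end{equation}
The functional $\langle F\rangle=\int F\varphi/\int\varphi^2$ is thus bounded on $L^\infty$ uniformly in $n$, and $\langle q\varphi\rangle\lesssim n^{-1/2}$.

\begin{lemma}\label{leminv}
Let $\|F\|_{L^\infty}\le1$.
\begin{itemize}
\item[(a)] If $(\mathcal H-E)v=F$ and $\langle v\rangle=\langle F\rangle=0$, then $\|v\|_{L^\infty}+n^{-1/4}\|v'\|_{L^\infty}\lesssim n^{-1/8}$.
\item[(b)] If $(r^2-\partial_y^2)v=F$ with $r\ge1$, then $r^2\|v\|_{L^\infty}+r\|v'\|_{L^\infty}\lesssim1$.
\item[(c)] If $(-2n-\partial_y^2)v=F$, then $n^{1/2}\|v\|_{L^\infty}+\|v'\|_{L^\infty}\lesssim1$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a), the spectral gap gives $\|v\|_{L^2}\lesssim n^{-1/2}$. The quadratic form then gives $\|v'\|_{L^2}\lesssim n^{-1/4}$, and the equation gives $\|v''\|_{L^2}\lesssim n^{1/2}$. Now interpolate.

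Parts (b) and (c) follow from the explicit Green's functions on the circle. In (c) this is $-\cos(r(\pi-|y|))/(2r\sin\pi r)$ with $r=\sqrt{2n}=k+\frac12+O(1/k)$, so that $|\sin\pi r|\ge1/2$.
\end{proof}

\subsection{A trapped travelling wave}

Let $a=(\log n)^2$ and $\D=-i\partial_\theta$. For $V=\sum_jV_j(y)\e^{ij\theta}$, set
\[
\|V\|_Y=\sum_j\|V_j\|_{L^\infty},\qquad\|V\|_X=\|V\|_Y+\|\D V\|_Y+n^{-1/4}\|\partial_yV\|_Y .
\]
Note that $Y$ is a Banach algebra. Put $G=2a^2\langle\varphi^3\rangle$, so that $G\sim a^2$ by \eqref{phi}.

\begin{proposition}\label{propwave}
For large $n$, \eqref{zeta} has a smooth solution
\[
\zeta=n^{-1}V(\theta,y),\qquad\theta=-nx_1-\Omega t,\qquad\Omega=n^2-2n+E+E_1\in\R,
\]
such that
\begin{equation}\label{wave}
\|V-a\varphi\e^{i\theta}\|_X=O^*(n^{-1/8}),\qquad E_1=\langle p_1\varphi\rangle-G+O^*(n^{-1/8}).
\end{equation}
The corresponding map $u_n$ satisfies $\sup_t\|u_n-u_*\|_{H^\sigma}=O^*(n^{\sigma-9/8})$.
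\end{proposition}

\begin{proof}
With this ansatz, \eqref{zeta} becomes
\[
\big(n^2\D(\D-1)+(nq-E-E_1)\D-\partial_y^2\big)V+\mathcal G(V)=0,
\]
where
\begin{equation}\label{calG}
\mathcal G(V)=p_1V+p_2\bar V-2\bar V(\D V)^2+2\sin\vartheta\,(V+\bar V)\D V+\mathcal G_1(V).
\end{equation}
For $\|V\|_X\lesssim a$, the map $\mathcal G_1\colon X\to Y$ and its derivative are $O^*(n^{-3/4})$. Since $K_1$ has imaginary coefficients and $K_2$ has real ones, $\mathcal G$ preserves the class of $V$ whose coefficients $V_j$ are all real. We work in this class.

Write $V=a\varphi\e^{i\theta}+W$ with $\langle W_1\rangle=0$, and define $E_1=a^{-1}\langle\mathcal G(V)_1\rangle$. We have to solve
\begin{align*}
(\mathcal H-E)W_1&=E_1V_1-\mathcal G(V)_1,\\
\big(n^2j(j-1)-\partial_y^2\big)W_j&=-(nq-E-E_1)jW_j-\mathcal G(V)_j,\qquad j\ne0,1,\\
L_0W_0&=-\big(\mathcal G(V)-p_1V-p_2\bar V\big)_0 .
\end{align*}
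The choice of $E_1$ makes the first equation solvable. Inverting the left-hand sides defines a map on the ball $\|W\|_X\le n^{-1/10}$. We estimate its three parts.

By Lemma \ref{leminv}(a), the first part has size and Lipschitz constant $O^*(n^{-1/8})$.

In the second part, the inverse has norm $O(n^{-5/4})$ from $Y$ to $X$, by Lemma \ref{leminv}(b). This part therefore has Lipschitz constant $O^*(n^{-1/4})$, and it is $O^*(n^{-5/4})$ at $W=0$.

For the third part, the quadratic and cubic terms of \eqref{calG}, as well as their derivatives, contain a factor $V$, $\bar V$ or $\D V$. By \eqref{phi}, such a factor is $O(an^{-1/4}+\|W\|_X)$ in $L^1$. This part therefore has Lipschitz constant $O^*(n^{-1/10})$, and it is $O^*(n^{-1/4})$ at $W=0$.

The map is thus a contraction, and its fixed point satisfies \eqref{wave}. Consequently
\[
\|\zeta\|_{L^\infty}=O^*(n^{-1}),\qquad\|\nabla\zeta\|_{L^\infty}=O^*(1),\qquad\|\nabla\zeta\|_{L^2}=O^*(n^{-1/8}).
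\]
Since $\partial_t\zeta=(\Omega/n)\partial_1\zeta$, equation \eqref{zeta} is elliptic at fixed time. It gives $\|\Delta\zeta\|_{L^2}=O^*(n^{7/8})$ and, by elliptic regularity, $\|\zeta\|_{C^l}\le n^{C_l}$ for all $l$. Hence $u_n-u_*$ is $O^*(n^{-1/8})$ in $H^1$ and $O^*(n^{7/8})$ in $H^2$. Interpolation gives the last assertion.
\end{proof}

\subsection{Modulational instability}

\begin{proposition}\label{propinst}
For large $n$ there are a number $\Lambda_n\gtrsim(\log n)^2$ and a smooth solution $\dot\zeta$ of the linearization of \eqref{zeta} at $\zeta$ such that, for all $l$,
\[
\|\dot\zeta(t)\|_{L^2}\ge n^{-1}\e^{\Lambda_nt},\qquad\|\dot\zeta(t)\|_{H^l}\le n^{C_l}\e^{\Lambda_nt}.
\]
\end{proposition}

\begin{proof}
Consider the linearized equation together with its conjugate, as a complex linear system for a pair $(\zeta^+,\zeta^-)$. If this pair is a solution, then $\dot\zeta=\zeta^++\overline{\zeta^-}$ solves the linearized equation. We look for
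\[
\zeta^\pm=\e^{-i(x_1+\eta t)}W^\pm(\theta,y),\qquad\eta=2n-2+\xi,\qquad\xi\in\mathbb C,\quad|\xi|\le a^2 .
\]
The system becomes $\mathcal L^\pm W^\pm+\mathcal B^\pm(W^+,W^-)=0$, where
\[
\mathcal L^\pm=(n\D+1)^2\mp(\Omega\D+\eta)\mp2\cos\vartheta\,(n\D+1)-\partial_y^2 .
\]
By \eqref{wave} and \eqref{calG}, up to an operator of norm $O^*(n^{-1/8})$ from $X^2$ to $Y$,
\begin{align*}
\mathcal B^+={}&(p_1-4a^2\varphi^2\D)W^++(p_2-2a^2\varphi^2\e^{2i\theta})W^-\\
&+2a\varphi\sin\vartheta\,\big(\e^{i\theta}(W^++W^-)+2\cos\theta\,\D W^+\big).
\end{align*}
The operator $\mathcal B^-$ is obtained by exchanging $W^+$ with $W^-$ and replacing $(\e^{i\theta},\D)$ by $(\e^{-i\theta},-\D)$. On the $j$-th harmonic,
\[
\mathcal L^\pm=
\begin{cases}
\mathcal H-E+(1-E_1\mp\xi\pm q),&j=\pm1,\\
\mp2n-\partial_y^2+O^*(1),&j=0,\\
n^2j(j\mp1)-\partial_y^2+O(n|j|),&\text{otherwise},
\end{cases}
\]
where in the first line the sign of $j$ is that of $\mathcal L^\pm$.

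Write $W^\pm=c_\pm\varphi\e^{\pm i\theta}+Z^\pm$ with $\langle Z^\pm_{\pm1}\rangle=0$. Set aside the two scalar equations obtained by applying $\langle\cdot\rangle$ to the harmonic $\pm1$ of the equation for $W^\pm$. By Lemma \ref{leminv}, a Neumann series solves all the other equations. The solution is linear in $c=(c_+,c_-)$, holomorphic in $\xi$, and satisfies $\|Z^\pm\|_X=O^*(n^{-1/8})|c|$.

By the formula for $E_1$ in \eqref{wave}, the two remaining equations are
\[
\left[\begin{pmatrix}1-G-\xi&-G\\-G&1-G+\xi\end{pmatrix}+O^*(n^{-1/8})\right]c=0 .
\]
The determinant is $1-2G-\xi^2+o(1)$. By Rouch\'e's theorem it has a zero with $|\xi-i\sqrt{2G-1}|<1$. Take a unit null vector $c$, and put $\Lambda_n={\rm Im}\,\xi\sim a$.

The upper bounds follow from elliptic regularity, as before. The $x_1$-frequencies of $\zeta^+$ and $\overline{\zeta^-}$ are congruent modulo $n$ to $-1$ and $1$ respectively, so these two functions are orthogonal. Since $\|W^\pm\|_{L^2}\gtrsim|c_\pm|n^{-1/8}$, the lower bound follows.
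\end{proof}

\subsection{Failure of weak Lipschitz dependence}

Fix a large $n$. Let $w_h$ be the map corresponding to $\zeta+h\dot\zeta$. It solves \eqref{LL} on $[0,T]$ up to an error $O_n(h^2)$. Let $v_h$ be the exact solution with the same data.

As long as $\|v_h-u_n\|_{C^2}\le1$, Lemma \ref{lemhigh} bounds every $H^l$ norm of $v_h$ uniformly in $h$, and Lemma \ref{lemdiff} gives $\|v_h-w_h\|_{L^2}=O_n(h^2)$. By interpolation and continuity, $v_h$ exists on $[0,T]$ for small $h$ and converges smoothly to $u_n$. In particular, the smallness condition of Theorem \ref{thm1} holds.

Let $\dot u=\partial_hw_h|_{h=0}$. Up to constants, it obeys the bounds of Proposition \ref{propinst}. Using $\|f\|_{L^2}^2\le\|f\|_{H^K}\|f\|_{H^{-K}}$, we find
\[
\lim_{h\to0}\frac{\|v_h(T)-u_n(T)\|_{H^{-K}}}{\|v_h(0)-u_n(0)\|_{H^K}}=\frac{\|\dot u(T)\|_{H^{-K}}}{\|\dot u(0)\|_{H^K}}\ge n^{-C_K}\e^{cT(\log n)^2}.
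\]
The right-hand side tends to infinity with $n$. Taking $v_n=v_h$ with $h$ small proves Theorem \ref{thm1}. \qed

\section{Proof of Theorem \ref{thm2}}

Fix $s$ and $\eps\in(0,1/2)$ such that
\[
\frac{d+2}4<s<\min\Big(\sigma,\frac{d+1}2\Big),\qquad1+2\eps\le\min\Big(s,2s-\frac d2\Big),
\]
and put $\beta_*=2s-\frac12$. Let $\Sigma_{R,\lambda}$ be the event
\[
\|g_1\|_{L^\infty}\le R,\qquad\|g_\mu-g_{\mu/2}\|_{L^\infty}\le R\mu^{-s}\quad\text{for all dyadic }2\le\mu\le\lambda .
\]
By Gaussian tail bounds, almost surely there is an $R$ for which this holds for all $\lambda$. The main step of the proof is the following improvement of an a priori bound.

\begin{proposition}\label{key}
Let $T\le1$. Let $\A\subset\Sigma_{R,\lambda}$ be any event, depending only on $(\gamma_k)_{|k|\le\lambda}$, on which $u=u_\lambda$ exists on $[0,T]$ and satisfies
\begin{equation}\label{boot}
\|u\|_{L^2C^{1+\eps}}\le1 .
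\end{equation}
Then, for all dyadic $\kappa$ and $1\le p<\infty$,
\[
\big(\E\,\mathbf 1_\A\|P_\kappa u\|_{L^2L^\infty}^p\big)^{1/p}\le C_{p,R}\,\kappa^{-1-4\eps/3}.
\]
The constant does not depend on $\lambda$, $T$ or $\A$.
\end{proposition}

The proof occupies Sections \ref{s41}--\ref{s44}, where all random variables are defined on $\A$.

\subsection{Estimates for the fluctuation}\label{s41}

For dyadic $\mu$, a \emph{$\mu$-fiber} is a subset of $\A$ obtained by fixing $(\gamma_k)_{|k|\le\mu}$. Let $\E_\mu$ be the Gaussian average over the $\mu$-fiber; it is the identity if $\mu\ge\lambda$. A quantity is \emph{$\mu$-measurable} if it is constant on these fibers.

The operators $\E_\mu$ are conditional expectations for the measure restricted to $\A$. They are therefore contractions on $L^p(\A)$, and $\E_\mu\E_{\mu'}=\E_\mu$ for $\mu\le\mu'$. We do not normalize the measure in $L^p(\A)$. If $q$ is the measure of the fiber and $\ell=2+\log(1/q)$, then
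\[
\|\ell\|_{L^p(\A)}^p=\E\big[q(2+\log(1/q))^p\big]\lesssim_p1 .
\]
We may thus apply Lemma \ref{lemG} on each fiber at no cost.

Let $c>0$ be a small parameter. Put $\nu=\mu^{1+c}$, and let $\kappa^-$ be the largest dyadic number with $(\kappa^-)^{1+2c}\le\kappa$. We write
\[
X\preceq B\qquad\text{if}\qquad\|X\|_{L^p(\A)}\le C_{p,c,R}\,\mu^{Cc}B\quad\text{for all }p<\infty,
\]
where the constant $C$ in the exponent depends only on $d,s,\eps$. Such bounds may be multiplied, and they are preserved by conditional expectations. We may always assume that $\mu$ is large in terms of $c$ and $R$, since the conclusions we seek are trivial otherwise.

Energy conservation and Lemma \ref{lemhigh} give
\begin{equation}\label{sure}
\|u\|_{L^\infty H^1}+\|u\|_{L^\infty C^{\eps/2}}\lesssim1 .
\end{equation}
By Lemma \ref{lemdiff}, two points $\gamma,\gamma'$ of the same $\mu$-fiber satisfy
\begin{equation}\label{Lip}
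\|u-u'\|_{L^\infty L^2}\lesssim\min\big(\mu^{-s},\ \mu^{-s-d/2}|\gamma-\gamma'|\big).
\end{equation}

Let $\kappa\lesssim\mu^{1+2c}$. By Bernstein's inequality, $P_{\le\kappa}u(t,x)$ is $O(\kappa^{d/2}\mu^{-s-d/2})$-Lipschitz on each fiber. By \eqref{weak} and \eqref{sure}, it is also $O(\kappa^{d+1})$-Lipschitz in $(t,x)$. Apply \eqref{G1}, with $p$ large, on a net of $\mu^{O(1)}$ points $(t,x)$. This gives
\begin{equation}\label{flat}
\|P_{\le\kappa}(u-\E_\mu u)\|_{L^\infty L^\infty}\preceq\mu^{-s}.
\end{equation}

It remains to estimate the mean. For $1\le\beta\le\beta_*$, let $S(\beta)$ be the statement
\[
\|P_{>\nu}\E_\mu u\|_{L^\infty L^2}\preceq\mu^{-\beta}\qquad\text{for all dyadic $\mu$ and all small $c$.}
\]
By \eqref{sure}, $S(1)$ holds. We now assume $S(\beta)$, set
\[
b=\min(s,\beta),\qquad\beta'=\min(\beta+\eps/2,\beta_*),
\]
and aim to prove $S(\beta')$. Define
\[
w_\mu=P_{\le\nu}\E_\mu u,\qquad h_\mu=u-w_\mu=P_{\le\nu}(u-\E_\mu u)+P_{>\nu}u .
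\]

\begin{lemma}\label{lemh}
We have $\|h_\mu\|_{L^\infty L^\infty}\to0$ uniformly on $\A$ as $\mu\to\infty$, at a rate independent of $\lambda,T,\A$. Moreover,
\begin{gather*}
\|h_\mu\|_{L^\infty L^\infty}\preceq\mu^{-\eps/2},\qquad\|h_\mu\|_{L^2L^\infty}\preceq\mu^{-1-\eps},\qquad\|\E_\mu h_\mu\|_{L^\infty L^2}\preceq\mu^{-\beta},\\
\|h_\mu\|_{L^\infty L^2}+\mu^{-1}\|\nabla h_\mu\|_{L^\infty L^2}\preceq\mu^{-b},\qquad\big\||h_\mu|^2\big\|_{L^\infty L^2}\preceq\mu^{-\beta'}.
\end{gather*}
\end{lemma}

\begin{proof}
Uniform smallness follows by interpolating \eqref{Lip} with \eqref{sure}. The first three bounds follow from \eqref{flat}, \eqref{sure}, \eqref{boot} and $S(\beta)$.

For dyadic $\kappa\gtrsim\nu$, write $P_\kappa u=P_\kappa(u-\E_{\kappa^-}u)+P_\kappa\E_{\kappa^-}u$, and apply \eqref{flat} and $S(\beta)$ at the level $\kappa^-$. Summing in $\kappa$, we get $h_\mu=h'+h''$ with
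\[
\|h'\|_{L^\infty L^\infty}\preceq\mu^{-s},\qquad\|h''\|_{L^\infty L^2}\preceq\mu^{-\beta}.
\]
If $b>1$ the same sums converge after one differentiation. If $b=1$ the bound for $\nabla h_\mu$ is \eqref{sure}. Finally, $|h_\mu|^2\le|h'|^2+2|h_\mu||h''|$ gives the last bound.
\end{proof}

\subsection{Derivation of the equation around the mean}\label{s42}

Embed $T_p\N$ in $\mathbb C^N$ by $V\mapsto(V-iJV)/\sqrt2$, so that $J$ becomes multiplication by $i$. Let $\pi_p$ be the Hermitian projection onto the image. Then $d+[\pi,d\pi]$ is a unitary connection on $\N\times\mathbb C^N$ which extends the Levi-Civita connection.

We need a smooth map $\Theta(p,q)\in T_p\N$, defined near the diagonal, which is holomorphic in $q$ and satisfies
\[
\Theta(p,q)=\exp_p^{-1}q+O(|p-q|^3).
\]
In a holomorphic chart, $q-p+\frac12\Gamma_p(q-p,q-p)$ has these properties, because the Christoffel symbols $\Gamma_p$ of a K\"ahler metric are complex bilinear. We patch these maps with a partition of unity in $p$.

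In normal coordinates, $\exp_p^{-1}q=q-p+O(|p|^3+|q|^3)$. Hence $\nabla^2\Theta$ vanishes on the diagonal, and $\nabla_p\Theta=-{\rm Id}+O(|p-q|^2)$. Set
\[
U=\Pi w_\mu,\qquad\psi=\Theta(U,u)\in\mathbb C^N .
\]
The map $U$ is $\mu$-measurable, and
\begin{equation}\label{upsi}
|\psi|\lesssim|h_\mu|,\qquad u=U+\sqrt2\,{\rm Re}\,\psi+O(|\psi|^2).
\end{equation}
Let $D_\alpha=\partial_\alpha+A_\alpha$ now denote the extended connection pulled back by $U$, and let $W=(U,u)$. Since $\Theta$ is holomorphic in $q$, the terms containing $\partial_tu$ and $\tau(u)$ cancel in the chain rule. We obtain
\begin{equation}\label{chain}
(iD_t+D_jD_j)\psi=i\nabla_p\Theta(\partial_tU)+\nabla_p\Theta(\tau(U))+\nabla^2\Theta(\partial_jW,\partial_jW).
\end{equation}

Define $m(t)^2=1+\E_\mu\|u(t)\|_{C^{1+\eps}}^2$, so that $\|m\|_{L^2}\lesssim1$. We write $O_\nu(M)$ for a $\mu$-measurable function whose spatial derivatives of each order $k$ are $O(\nu^kM(t))$. By the definition of $w_\mu$ and \eqref{weak},
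\begin{equation}\label{U}
\partial U=O_\nu(\min(m,\nu)),\qquad\partial_tU=O_\nu(\nu m)+O_\nu(m^2).
\end{equation}
Regard $u$ as a smooth function of $(U,\psi)$, and expand the coefficients of \eqref{chain} in $\psi$. This gives
\begin{equation}\label{eq}
\mathcal L\psi:=(iD_t+D_jD_j-\mathcal V)\psi=f+\sum_MB_MM+\mathcal R .
\end{equation}
Here $\mathcal V=O_\nu(m^2)$ is a real-linear matrix potential and $f=O_\nu(\nu m^2)$. The sum runs over finitely many monomials in the components of $\psi$ and $\bar\psi$, of the following types:
\begin{itemize}
\item \emph{quadratic:} $M=\nu\psi\psi$ or $M=\psi\,\partial\psi$, with $B_M=O_\nu(m)$;
\item \emph{cubic:} $M=\psi\,\partial\psi\,\partial\psi$, with $B_M=O_\nu(1)$.
\end{itemize}
The remainder satisfies $|\mathcal R|\lesssim(m^2+\nu^2|\psi|^2+|\nabla\psi|^2)|\psi|^2$.

Composition estimates and \eqref{boot}--\eqref{sure} give
\begin{equation}\label{psisure}
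\|\psi\|_{L^\infty L^\infty}+\|\psi\|_{L^\infty H^1}+\|\psi\|_{L^2C^{1+\eps}}\lesssim1 .
\end{equation}
Together with Lemma \ref{lemh}, this yields
\begin{equation}\label{rem}
\|\mathcal R\|_{L^1L^2}\preceq\mu^{-\beta'}.
\end{equation}

The flow of $\mathcal L$ preserves smoothness at the scale $\nu$.

\begin{lemma}\label{lemlin}
Let $\|v\|_{(k)}=\sum_{j\le k}\nu^{-j}\|\partial^jv\|_{L^2}$. For every $k\ge0$,
\[
\sup_t\|v\|_{(k)}\lesssim_k\|v(0)\|_{(k)}+\int_0^T\|\mathcal Lv\|_{(k)}\,dt .
\]
\end{lemma}

\begin{proof}
For $k=0$ this holds because the connection is unitary and $\mathcal V\in L^1L^\infty$. Since $A_j=O_\nu(\nu)$, replacing $\partial$ by $D$ gives an equivalent norm. The curvature is bilinear in the derivatives of $U$, so \eqref{U} gives
\[
[D_j,D_l]=O_\nu(m^2),\qquad[D_t,D_j]=O_\nu(\nu m^2).
\]
Hence $\nu^{-k}\|[\mathcal L,D^k]v\|_{L^2}\lesssim m^2\|v\|_{(k)}$, and Gronwall's inequality applies.
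\end{proof}

\subsection{Bilinear and trilinear estimates}\label{s43}

Put $\kappa_0=\mu^{1+2c}$. Let $Q_{\kappa_0}=P_{\le\kappa_0}$, and let $Q_\kappa=P_\kappa$ for $\kappa=2^j\kappa_0$ with $j\ge1$. We use only $\kappa\le\Lambda$, where $\Lambda$ is of this form and $\Lambda\sim\mu^{(2s+1)/\eps}$. Losses $\kappa^{Cc}$ are then absorbed by the notation $\preceq$.

\begin{lemma}\label{lemblock}
For such $\kappa$, let $F=(i\partial_t+\Delta)(\psi-\E_{\kappa^-}\psi)$. Then
\begin{gather}
\|Q_\kappa\psi\|_{L^2L^\infty}\preceq\kappa^{-1-\eps},\qquad\|Q_\kappa\E_{\kappa^-}\psi\|_{L^\infty L^2}\preceq\kappa^{-\beta},\label{block}\\
\int_0^T\big(\E_{\kappa^-}\|F(t)\|_{L^2}^2\big)^{1/2}dt\preceq\kappa^{1-b}.\label{force}
\end{gather}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{psisure} if $\kappa>\kappa_0$, and from Lemma \ref{lemh} if $\kappa=\kappa_0$.

Let $w=w_{\kappa^-}$ and $h=h_{\kappa^-}$, and note that $\kappa^-\ge\mu$. Taylor's formula gives
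\[
\psi=\Theta(U,\Pi w)+Gh+O(|h|^2),
\]
with $G$ bounded and $\kappa^-$-measurable. If $\kappa=\kappa_0$, the first term vanishes. Otherwise its $k$-th derivatives are $O((\kappa^-)^{(1+c)k})$, so its image under $Q_\kappa$ is smaller than any power of $\kappa^{-1}$. The second bound now follows from Lemma \ref{lemh}.

By \eqref{chain}, $(i\partial_t+\Delta)\psi=\Psi(u)$. Here $\Psi(v)$ is a linear expression in $(\partial_tU,\partial^2U)$ plus a quadratic one in $(\partial U,\partial v)$, with coefficients that are smooth functions of $(U,\Pi v)$. Therefore
\begin{align*}
|\Psi(u)-\Psi(w)|\lesssim{}&\big(|\partial_tU|+|\partial^2U|+|\partial U|^2+|\partial w|^2\big)|h|\\
&+\big(|\partial U|+|\partial w|+|\partial u|\big)|\nabla h| .
\end{align*}
The first bracket is $\kappa^-$-measurable and is $O(\nu)$ in $L^1L^\infty$. The second is $O(1)$ in $L^2L^\infty$. Since $\Psi(w)$ is $\kappa^-$-measurable,
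\[
\E_{\kappa^-}\|F\|_{L^2}^2\le\E_{\kappa^-}\|\Psi(u)-\Psi(w)\|_{L^2}^2 .
\]
Now \eqref{force} follows from Lemma \ref{lemh}, using Cauchy--Schwarz in $t$ for the second term.
\end{proof}

\begin{proposition}\label{propM}
We have $\|P_{>\mu}\E_\mu M\|_{L^2L^2}\preceq\mu^{-\beta'}$ for quadratic $M$, and $\|P_{>\mu}\E_\mu M\|_{L^1L^2}\preceq\mu^{-\beta'}$ for cubic $M$.
\end{proposition}

\begin{proof}
By \eqref{psisure}, replacing $\psi$ by $P_{\le\Lambda}\psi$ costs $O(\nu\Lambda^{-\eps})\preceq\mu^{-2s}$. We are left with $O(\log^3\mu)$ terms, each a bounded multiple of
\[
\kappa_1\psi_1\psi_2\qquad\text{or}\qquad\kappa_1\kappa_2\psi_1\psi_2\psi_3,\qquad\kappa_1\ge\kappa_2\ge\kappa_3\ge\mu .
\]
Here $\psi_j$ is a component of $Q_{\kappa_j}\psi$, of $\kappa_j^{-1}\partial Q_{\kappa_j}\psi$, or of a conjugate of these. It obeys \eqref{block}. Write $\E'=\E_{\kappa_1^-}$ and $\wt\psi_j=\psi_j-\E'\psi_j$. We shall bound every contribution by
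\[
\mu^{-\beta-\eps}+\mu^{1/2-s-b}\lesssim\mu^{-\beta'}.
\]

\emph{Step 1. Correlations.} For $l=2,3$, let $K=\E'[\wt\psi_1\otimes\dots\otimes\wt\psi_l]$. On a $\kappa_1^-$-fiber $U$ is constant, so each $\psi_j$ obeys \eqref{Lip} with $\kappa_1^-$ in place of $\mu$. Choose the signs in $\mathcal S$ according to the conjugations. Then $\mathcal SK$ is a sum of tensors like $K$, in which one factor is replaced by a block of $F$. By \eqref{G2}, \eqref{G3} and \eqref{force},
\[
\|K\|_{L^\infty L^2}+\kappa_1^{-1}\|\mathcal SK\|_{L^1L^2}\preceq\kappa_1^{-b-(l-1)(s+d/2)} .
\]
The averaging estimate \eqref{av} then gives, for dyadic $\rho$,
\begin{equation}\label{corr}
\|P_\rho\E'[\wt\psi_1\cdots\wt\psi_l]\|_{L^2L^2}\preceq\rho^{-1/2}\kappa_1^{-b-(l-1)s}.
\end{equation}
The bound for $l=2$ holds equally for $\E'[\wt\psi_1\wt\psi_3]$.

\emph{Step 2. Quadratic terms.} We have $\E_\mu=\E_\mu\E'$ and
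\[
\E'[\psi_1\psi_2]=\E'[\wt\psi_1\wt\psi_2]+\E'\psi_1\,\E'\psi_2 .
\]
By \eqref{corr}, summed over $\rho>\mu$, the first term contributes $\mu^{-1/2}\kappa_1^{1-s-b}\le\mu^{1/2-s-b}$. By \eqref{block}, the second contributes $\kappa_1^{1-\beta}\kappa_2^{-1-\eps}\le\mu^{-\beta-\eps}$.

\emph{Step 3. Cubic terms.} We have
\[
\E'[\psi_1\psi_2\psi_3]=\E'\psi_1\,\E'[\psi_2\psi_3]+\E'[\wt\psi_1\wt\psi_2\wt\psi_3]+\E'[\wt\psi_1\wt\psi_2]\,\E'\psi_3+\E'[\wt\psi_1\wt\psi_3]\,\E'\psi_2 .
\]
By \eqref{block}, the first term contributes $\kappa_1^{1-\beta}\kappa_2^{-\eps}\kappa_3^{-1-\eps}\le\mu^{-\beta-2\eps}$. By \eqref{corr}, the second contributes $\mu^{-1/2}\kappa_1^{2-2s-b}\le\mu^{1/2-s-b}$.

For the last two terms, let $\{j,l\}=\{2,3\}$ and $Z=\E'[\wt\psi_1\wt\psi_l]$. Then $\E_\mu[Z\,\E'\psi_j]=\E_\mu[Z\psi_j]$. With $\E''=\E_{\kappa_j^-}$, split
\[
Z\psi_j=(P_{>\mu}Z)\psi_j+(P_{\le\mu}Z)\E''\psi_j+(P_{\le\mu}Z)(\psi_j-\E''\psi_j).
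\]
By \eqref{corr} and \eqref{block}, and since $s+b\ge2$, the first piece contributes
\[
\kappa_1^{2-s-b}\mu^{-3/2}\le\mu^{1/2-s-b}.
\]
By \eqref{block}, $\|Z\|_{L^1L^\infty}\preceq(\kappa_1\kappa_l)^{-1-\eps}$. The second piece therefore contributes
\[
\kappa_1\kappa_2(\kappa_1\kappa_l)^{-1-\eps}\kappa_j^{-\beta}\le\mu^{-\beta-2\eps}.
\]
For the third piece we first apply $\E''$. If $K(x_1,x_2)$ has frequency $O(\rho)$ in $x_1$, then $\|{\rm tr}\,K\|_{L^2}\lesssim\rho^{d/2}\|K\|_{L^2}$ by Cauchy--Schwarz. Hence \eqref{G2}, \eqref{Lip} and \eqref{corr} give
\[
\big\|\E''[(P_\rho Z)(\psi_j-\E''\psi_j)]\big\|_{L^2L^2}\preceq\rho^{d/2}\kappa_j^{-s-d/2}\rho^{-1/2}\kappa_1^{-s-b}.
\]
Summing over $\rho\le\mu$ and multiplying by $\kappa_1\kappa_2$, we get at most $\mu^{3/2-2s-b}\le\mu^{1/2-s-b}$.
\end{proof}

\subsection{Estimates for the mean}\label{s44}

The coefficients of \eqref{eq} are $\mu$-measurable, so $\E_\mu$ commutes with $\mathcal L$. Write $\E_\mu\psi=v_1+v_2$, where
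\[
\mathcal Lv_1=f+\sum_MB_MP_{\le\mu}\E_\mu M,\qquad v_1(0)=\Theta\big(U(0),\phi_{\min(\mu,\lambda)}\big)=O_\nu(1).
\]
By \eqref{psisure} and Lemma \ref{lemlin}, $\sup_t\|v_1\|_{(k)}\lesssim_k\nu$ for every $k$. Consequently the parts of $v_1$ and of $U$ at frequencies $\gtrsim\mu^{1+2c}$ are smaller than any power of $\mu^{-1}$, uniformly in $(t,x)$.

Let $g'=g_\lambda-g_{\min(\mu,\lambda)}$. Taylor's formula gives
\[
|v_2(0)|\lesssim|\E_\mu g'|+\mu^{-2s}.
\]
For each unit vector $v\in L^2$, the variable $\langle g',v\rangle$ is a centered Gaussian with standard deviation at most $\mu^{-s-d/2}$. By \eqref{transfer}, $\|\E_\mu g'\|_{L^2}\preceq\mu^{-s-d/2}$. This is at most $\mu^{-\beta_*}$, because $s<(d+1)/2$. Combining it with \eqref{rem}, Proposition \ref{propM} and Lemma \ref{lemlin}, we get
\begin{equation}\label{v2}
\|v_2\|_{L^\infty L^2}+\|\mathcal Lv_2\|_{L^1L^2}\preceq\mu^{-\beta'}.
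\end{equation}
By \eqref{upsi},
\begin{equation}\label{mean}
\E_\mu u=U+\sqrt2\,{\rm Re}(v_1+v_2)+O(\E_\mu|h_\mu|^2).
\end{equation}
Hence $\|P_{>\mu^{1+2c}}\E_\mu u\|_{L^\infty L^2}\preceq\mu^{-\beta'}$. Since $c$ is arbitrary, this is $S(\beta')$. After finitely many steps we reach $S(\beta_*)$.

\begin{proof}[Proof of Proposition \ref{key}]
Given $\kappa$, take $\mu=\kappa^-$, and use the above with $\beta=\beta'=\beta_*$. By \eqref{U},
\[
(i\partial_t+\Delta)v_2=\mathcal Lv_2-2\partial_j(A_jv_2)+O(\nu m^2|v_2|),\qquad|A_j|\lesssim m .
\]
Therefore \eqref{Str} and \eqref{v2} give
\[
\|P_\kappa v_2\|_{L^2L^\infty}\preceq\mu^{\frac{d-1}2-\beta_*}=\mu^{\frac d2-2s}\le\mu^{-1-2\eps}.
\]
By Lemma \ref{lemh}, the last term of \eqref{mean} is $\preceq\mu^{-1-3\eps/2}$ in $L^2L^\infty$. Adding the fluctuation bound \eqref{flat}, we obtain $\|P_\kappa u\|_{L^2L^\infty}\preceq\kappa^{-1-3\eps/2}$. It remains to fix $c$ small enough.
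\end{proof}

\subsection{Convergence and uniqueness}

Let $T_\lambda$ be the supremum of the times $T\le1$ for which $u_\lambda$ exists on $[0,T]$ and satisfies \eqref{boot}. By Lemma \ref{lemhigh}, $u_\lambda$ is smooth on $[0,T_\lambda]$, and equality holds in \eqref{boot} at $T=T_\lambda$ if $T_\lambda<1$. The same lemma and compactness show that the sets $\{T_\lambda\ge t\}$ are closed. Put
\[
Z_{\lambda,\kappa}=\kappa^{1+\eps}\|P_\kappa u_\lambda\|_{L^2(0,T_\lambda;L^\infty)} .
\]

Apply Proposition \ref{key} with $T=t$ and $\A=\Sigma_{R,\lambda}\cap\{T_\lambda\ge t\}$, for each multiple $t\le1$ of $\kappa^{-4}$. Since $u_\lambda$ is bounded, an interval of length $\kappa^{-4}$ contributes only $O(\kappa^{\eps-1})$ to $Z_{\lambda,\kappa}$. Hence, for every $p$,
\[
\E\,\mathbf 1_{\Sigma_{R,\lambda}}Z_{\lambda,\kappa}^p\lesssim_{p,R}\kappa^{4-p\eps/3}.
\]
By the Borel--Cantelli lemma, almost surely $Z_{\lambda,\kappa}\le\kappa^{-\eps/4}$ for all large $\lambda$ and all $\kappa\ge\lambda^{1/(d+4)}$.

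On $[0,\min(T_\lambda,T_{2\lambda})]$, Lemma \ref{lemdiff} gives $\|u_{2\lambda}-u_\lambda\|_{L^\infty L^2}\lesssim\lambda^{-1}$. We use this and Bernstein's inequality for $\kappa\le(2\lambda)^{1/(d+4)}$, and the bound on $Z$ for larger $\kappa$. On this interval, for large $\lambda$, we get
\begin{equation}\label{Cauchy}
\|u_{2\lambda}-u_\lambda\|_{L^2C^{1+\eps}}\le C_R\,\lambda^{-\eps/(4d+16)}.
\end{equation}

Choose $\lambda_0$ so that \eqref{Cauchy} holds for $\lambda\ge\lambda_0$ and its right-hand sides sum to at most $1/4$. Then choose $0<T<\min_{\lambda\le\lambda_0}T_\lambda$ with $\|u_{\lambda_0}\|_{L^2(0,T;C^{1+\eps})}\le1/4$.

Suppose there were a first $\lambda$ with $T_\lambda\le T$. Then \eqref{Cauchy} would give $\|u_\lambda\|_{L^2(0,T_\lambda;C^{1+\eps})}\le1/2$, whereas this norm equals $1$. So all the $u_\lambda$ exist on $[0,T]$, and they converge in $L^2C^{1+\eps}$.

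Finally, let $0\le r<r'<\sigma<k$ with $k$ an integer. Almost surely
\[
\|\phi_{2\lambda}-\phi_\lambda\|_{L^2}\lesssim\lambda^{-r'},\qquad\|\phi_\lambda\|_{H^k}\lesssim\lambda^{k-r'}.
\]
Lemmas \ref{lemdiff} and \ref{lemhigh} propagate both bounds to $[0,T]$. Interpolation gives $\|u_{2\lambda}-u_\lambda\|_{L^\infty H^r}\lesssim\lambda^{r-r'}$, so $u_\lambda$ converges in $C([0,T];H^r)$. By \eqref{sure} it also converges uniformly, and we can pass to the limit in \eqref{weak}. Uniqueness and Lipschitz dependence follow from Lemma \ref{lemdiff}. This proves Theorem \ref{thm2}. \qed

\end{document}
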